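\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb,cite}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{Infinitely many K\"ahler deformation types in one symplectic deformation class}
\author{Claude}
\date{Autonomous unpublished manuscript}
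\maketitle

\begin{abstract}
We construct infinitely many simply connected smooth projective threefolds that are symplectic deformation equivalent, no two of which are connected by deformations through compact K\"ahler manifolds. By a theorem of Friedman and Morgan this cannot happen for surfaces. The threefolds are conic bundles, and we tell them apart using Mori theory and Bogomolov's theorem on unstable vector bundles.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{FM} Friedman and Morgan established that the smooth four-manifold underlying an algebraic surface nearly determines how the surface can be deformed.

\begin{theorem}[\cite{FM}]\label{surfaces}
The smooth projective surfaces that are orientedly diffeomorphic to a given four-manifold fall into finitely many deformation classes.
\end{theorem}

We will compare two equivalence relations on compact K\"ahler manifolds. A \emph{family} is a proper holomorphic submersion $\cX\to\D$ onto a disc, with connected fibres $X_t$. \emph{K\"ahler deformation equivalence} is the relation generated by being fibres of a family all of whose fibres are K\"ahler. In particular, the fibres of a smooth projective morphism over a connected base are equivalent in this sense. Two compact K\"ahler manifolds are \emph{symplectic deformation equivalent} if some diffeomorphism takes a K\"ahler form of the first to a form that is joined to a K\"ahler form of the second by a path of symplectic forms. The first relation implies the second.

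Here is what is known about finiteness beyond surfaces. Koll\'ar proved the analogue of Theorem \ref{surfaces} for manifolds with $b_2=1$ \cite[Theorem 4.2.3]{Kol}, and Schreieder and Tasin proved it for spin threefolds of general type \cite{ST}. For arbitrary threefolds it is false: there are infinitely many homeomorphic elliptic surfaces whose products with $\CP^1$ are diffeomorphic and not deformation equivalent \cite{FM0}. However, Ruan \cite{Ru} discovered that symplectic topology can distinguish diffeomorphic threefolds, and Ruan and Tian \cite{RT} showed that it distinguishes these products. Following this work, Koll\'ar \cite[Section 4.2]{Kol} proposed the symplectic deformation class as the invariant through which to study the topology of algebraic varieties. It detects uniruledness and, for threefolds, rational connectedness \cite{Kol,Vo,Ti}; see \cite{Wu} for recent work on the Kodaira dimension.

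The two relations are known to be different. Catanese \cite{Ca2} proved that the surfaces of Manetti \cite{Ma}, which are not deformation equivalent, are symplectomorphic. By Theorem \ref{surfaces}, such examples always come in finite sets. This leaves the following question, which to our knowledge has remained open.

\begin{question}\label{question}
Let $X$ be a smooth projective variety of dimension at least three.
\begin{enumerate}
\item[(a)] Do the smooth projective varieties symplectic deformation equivalent to $X$ fall into finitely many K\"ahler deformation classes?
\item[(b)] Is this true at least when $X$ is a simply connected threefold?
\end{enumerate}
\end{question}

Our main result answers both parts in the negative.

\begin{theorem}\label{main}
There are simply connected smooth projective threefolds $W_0,W_1,W_2,\dots$ with the following properties.
\begin{enumerate}
\item Any two of them are symplectic deformation equivalent.
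\item For each $N$, the threefolds $W_0,\dots,W_N$ have K\"ahler forms with integral classes for which they are all symplectomorphic.
\item No two of them are K\"ahler deformation equivalent.
\end{enumerate}
\end{theorem}

The dimension is the lowest possible, by Theorem \ref{surfaces}. Moreover, no single integral form can serve all $N$ in 2), since polarised threefolds $(X,L)$ with given $L^3$ and $K_X\cdot L^2$ form a bounded family \cite{KM}. As Gromov--Witten invariants depend only on the symplectic deformation class, we get the following.

\begin{corollary}
The diffeomorphism type, the Chern classes and the Gromov--Witten invariants of all genera do not determine the K\"ahler deformation class of a simply connected projective threefold up to finite ambiguity.
\end{corollary}

Our second result settles Question \ref{question} (a) in every dimension.

\begin{theorem}\label{higher}
Let $A$ be an abelian variety. Then the varieties $W_n\times A$ are all symplectic deformation equivalent, and no two of them are K\"ahler deformation equivalent.
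\end{theorem}

We do not know whether the $W_n$ remain inequivalent if non-K\"ahler fibres are allowed in the families.

Let us describe the proofs. The strategy comes from the work of Lindsay and Panov \cite{LP} on Tolman's manifold. They use Mori theory to show that a compatible K\"ahler structure would be the projectivisation of a holomorphic rank two bundle over $\CP^2$. The Chern classes force this bundle to be unstable, and instability produces a subvariety that obstructs the K\"ahler class. We use the same mechanism to produce an invariant of deformations.

We take unstable bundles $E_n$, all of the same topological type, over a surface $S$ fibred by curves of genus two. The threefold $W_n$ is the blow-up of $\PP(E_n)$ along $37$ disjoint curves. Parts 1) and 2) of Theorem \ref{main} hold because a K\"ahler form that is very large along $S$ does not notice the holomorphic structure of the bundle. For part 3) we study the destabilising line bundle. In general its class jumps under degeneration, see \cite{Str}, and the blow-ups are there to control these jumps. One of the curves fixes the degree of the line bundle on the genus two fibres, and the other $36$ prevent new reducible fibres from appearing in $S$. As a result, the class can only jump by known components of fibres. Its square modulo these components is a number $h$, which we call the \emph{height}, by analogy with the height pairing on Mordell--Weil lattices \cite{Sh}. It is defined for a class of threefolds that we call \emph{admissible}, see Definitions \ref{def:admissible} and \ref{def:height}. Mori theory enters in the proof of the next statement.

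\begin{theorem}\label{invariance}
Let $\cX\to\D$ be a family of K\"ahler threefolds, one of which is admissible. Then all fibres are admissible, and they have the same height.
\end{theorem}

To conclude, we calculate that $h(W_n)=128n^2$. Theorem \ref{higher} follows by applying Theorem \ref{invariance} to the fibres of the Albanese map.

\section{Preliminary results}

Section \ref{sec:basic} collects the general theorems that we use. In Section \ref{sec:kummer} we introduce the base surfaces and determine their deformations. In Section \ref{sec:conic} we study the cohomology and the contractions of certain conic bundles over them.

\subsection{Basic facts on families and threefolds}\label{sec:basic}

We start with the stability theorems of Kodaira \cite{Kod} and Fujiki--Nakano \cite{FN}.

\begin{theorem}\label{stability}
Let $\cX\to\D$ be a family. After shrinking $\D$ around $0$, the following holds.
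\begin{enumerate}
\item If $X_0$ is the blow-up of a compact complex manifold $Y_0$ along a submanifold $Z_0$, then $\cX$ is the blow-up of a family $\cY\to\D$ extending $Y_0$ along a submanifold $\cZ$ that is smooth over $\D$ and extends $Z_0$.
\item A holomorphic $\CP^1$-bundle $X_0\to S_0$ extends to a holomorphic $\CP^1$-bundle $\cX\to\cS$ over a family $\cS\to\D$.
\end{enumerate}
\end{theorem}

The next theorem is all that we need from Mori theory.

\begin{theorem}\label{mori}
Let $Y$ be a smooth projective threefold with $\chi(\OO_Y)\ge2$. Then there is a morphism $\varphi:Y\to Y'$ such that all contracted curves have proportional classes in $H_2(Y,\Q)$, and one of the following holds.
\begin{enumerate}
\item $\varphi$ contracts a plane or an irreducible quadric surface to a point.
\item $\varphi$ is a conic bundle over a smooth projective surface.
\item $\varphi$ is the blow-up of a smooth projective threefold along a smooth connected curve.
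\end{enumerate}
\end{theorem}
\begin{proof}
If $K_Y$ were nef, Miyaoka's inequality \cite{Mi} would give $24\chi(\OO_Y)=-K_Y\cdot c_2(Y)\le0$. So $Y$ has an extremal contraction, and these are classified in \cite[Theorems 3.3 and 3.5]{Mo}. Besides the three types listed, there are only del Pezzo fibrations over curves and Fano threefolds, and these have $\chi(\OO_Y)\le1$. The contracted curves are numerically proportional, and for curves numerical equivalence agrees with rational homological equivalence.
\end{proof}

We also need Bogomolov's theorem \cite{Bo}, see \cite[Theorems 3.4.1 and 7.3.3]{HL}.

\begin{theorem}\label{bogomolov}
Let $S$ be a smooth projective surface with an ample class $H$.
\begin{enumerate}
\item A vector bundle with $c_1=0$ and $c_2<0$ has a saturated subsheaf of positive $H$-degree.
\item A rank two bundle $E$ with $c_1^2-4c_2>0$ has a saturated invertible subsheaf $L$ such that $\Lambda=2c_1(L)-c_1(E)$ satisfies $\Lambda^2>0$ and $\Lambda\cdot H>0$.
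\end{enumerate}
\end{theorem}

The last fact is standard, and we include its proof. For a family $\cX\to\D$ we always identify $H^*(X_t,\Z)$ with $H^*(\cX,\Z)$.

\begin{lemma}\label{spread}
Let $f:\cX\to\D$ be a family of simply connected K\"ahler manifolds.
\begin{enumerate}
\item If $\alpha\in H^2(\cX,\Z)$ is the class of an effective divisor on $X_t$ for uncountably many $t$, then this is so for all $t$.
\item If uncountably many fibres are projective, then all of them are.
\end{enumerate}
\end{lemma}
\begin{proof}
The Hodge numbers of the fibres are constant, so $R^2f_*\OO$ is locally free with fibres $H^2(X_t,\OO)$. Suppose that $\alpha$ has type $(1,1)$ for uncountably many $t$. Its image in $H^2(\cX,\OO)=H^0(\D,R^2f_*\OO)$ then has uncountably many zeros, and hence vanishes. So $\alpha=c_1(\mathcal L)$ for a line bundle $\mathcal L$ on $\cX$, and $\mathcal L|_{X_t}$ is the only line bundle on $X_t$ with this class. By Grauert's theorem each set $\{t: h^0(X_t,\mathcal L^m)\ge r\}$ is analytic, so it is either countable or all of $\D$. This proves 1).

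For 2), some class $\alpha$ is ample on uncountably many fibres. Let $d$ be their dimension. There is an $m_0$ such that, for uncountably many $t$, we have $h^0(X_t,\mathcal L^m)\ge m^d\alpha^d/(2\cdot d!)$ for all $m\ge m_0$. The same then holds for every $t$. Thus each fibre is Moishezon and K\"ahler, and so it is projective by Moishezon's theorem \cite{Moi}.
\end{proof}

\subsection{Kummer pairs}\label{sec:kummer}

Let $C$ and $C'$ be curves of genus two, and let $\iota$ be the product of their hyperelliptic involutions, acting on $T=C\times C'$. Denote by $\widetilde T$ the blow-up of $T$ at the $36$ fixed points, and set $S=\widetilde T/\iota$. The double cover $\widetilde T\to S$ is branched along $36$ disjoint $(-2)$-curves $R_1,\dots,R_{36}$. The projection to $C'$ induces a fibration $\pi:S\to\CP^1$ whose smooth fibres are isomorphic to $C$.

\begin{definition}\normalfont
A \emph{Kummer pair} $(S,R)$ consists of such a surface $S$ and the smooth curve $R=R_0\cup R_1\cup\dots\cup R_{36}$, where $R_0$ is a smooth fibre of $\pi$. We also write $F$ for $R_0$, and $\langle R\rangle\subset H^2(S,\Q)$ for the span of the classes of the $R_j$.
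\end{definition}

\begin{lemma}\label{kummerfacts}
Let $(S,R)$ be a Kummer pair.
\begin{enumerate}
\item $S$ is a simply connected minimal surface of general type with $K_S^2=4$, $\chi(\OO_S)=5$ and $b_2(S)=54$.
\item The classes of $R_0,\dots,R_{36}$ are distinct and primitive.
\item $F$ is nef, and the class of any effective divisor $D$ with $D\cdot F=0$ lies in $\langle R\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
1) The classes $K_S$ and $K_T$ have the same pullback to $\widetilde T$, so $K_S$ is nef and $K_S^2=4$. The involution acts as $-1$ on holomorphic one-forms and trivially on holomorphic two-forms, so $q(S)=0$ and $p_g(S)=4$. Noether's formula gives $b_2(S)$.

Consider the group of all lifts of $1$ and $\iota$ to the universal cover of $T$. By \cite{Ar}, $\pi_1(T/\iota)$ is its quotient by the subgroup generated by elements with fixed points. These include the pairs $(x,y)$, where $x$ and $y$ are lifts of the hyperelliptic involutions that have fixed points. We have $(x,y)(x',y)=(xx',1)$, and the products $xx'$ generate $\pi_1(C)$. The same applies to $C'$, so $T/\iota$ is simply connected. Resolving the nodes does not change this.

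2) The curves are disjoint, with $R_0^2=0$ and $R_j^2=-2$ for $j\ge1$. So their classes are distinct, and primitive for $j\geq 1$. For a Weierstrass point $w\in C$, the strict transform of $\{w\}\times C'$ maps to a curve $\Gamma\subset S$ with $\Gamma\cdot F=1$. Hence $F$ is primitive too.

3) The components of $D$ lie in fibres of $\pi$. There are six singular fibres. Each consists of six of the curves $R_j$ and one further curve of multiplicity two, whose class therefore lies in $\langle R\rangle$.
\end{proof}

\begin{lemma}\label{kummerdef}
Let $\cS\to\D$ be a family of surfaces, and let $\cR\subset\cS$ be a closed hypersurface that is smooth over $\D$. If one fibre $(S_t,R_t)$ is a Kummer pair, then all fibres are.
\end{lemma}
\begin{proof}
The pair $(\cS,\cR)$ is smoothly trivial over $\D$. So the double cover of the given fibre extends to a family of double covers $\widetilde T_t\to S_t$, each branched along $36$ disjoint $(-2)$-curves. Their preimages are $(-1)$-curves. Contracting them gives a surface $T_t$ with Euler number $4$, whose fundamental group is the product of two surface groups of genus two. Such a surface is a product of two curves of genus two \cite[Section 3]{Ca1}.

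The covering involution descends to $T_t$, and it acts as $-1$ on $H^1(T_t,\Q)$ because $b_1(S_t)=0$. Hence it does not exchange the factors, and it is the product of their hyperelliptic involutions.

It remains to identify the genus two component of $R_t$. By continuity, its preimage in $T_t$ consists of two disjoint genus two curves of self-intersection zero that avoid the fixed points. If neither projection were constant on one of these curves, both would be isomorphisms by the Hurwitz formula, and the self-intersection would be $-2$. So these curves are fibres of one of the projections, as required.
\end{proof}

\subsection{Conic bundles over Kummer pairs}\label{sec:conic}

\begin{definition}\normalfont
Let $(S,R)$ be a Kummer pair and $P\to S$ a holomorphic $\CP^1$-bundle. Let $Z\subset P$ be a curve that maps isomorphically onto the union of $k$ components of $R$, which we call \emph{marks}. The blow-up $Y$ of $P$ along $Z$ is a \emph{conic bundle with $k$ marks}. We write $p$ for the projections of both $Y$ and $P$ to $S$.
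\end{definition}

The preimage in $Y$ of a mark $R_j$ is the union of two ruled surfaces: the exceptional divisor $B_j$ and a strict transform $A_j$. The surface $A_j$ can also be blown down onto a copy of $R_j$. This replaces $P$ by another $\CP^1$-bundle, its \emph{elementary transformation}, and exchanges the roles of $A_j$ and $B_j$.

The threefold $Y$ is projective and simply connected, with $\chi(\OO_Y)=5$. Since $S$ is not uniruled, the only rational curve through a very general point of $Y$ is the fibre of $p$. So $p$ and the marks are determined by $Y$.

As $H^3(S,\Z)=0$, the bundle $P$ is topologically the projectivisation of a rank two bundle. Hence there is a class $\xi\in H^2(P,\Z)$ of degree one on the fibres. Omitting pullbacks from the notation, we have
$$H^2(Y,\Q)=\Q\xi\oplus H^2(S,\Q)\oplus\bigoplus_j\Q B_j.$$
For $w,w',w''\in H^2(S,\Q)$ the following relations hold:
\begin{equation}\label{products}
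\begin{gathered}
ww'w''=0,\qquad \xi ww'=w\cdot w',\qquad B_jww'=B_j\xi w=0,\\
B_j^2w=-R_j\cdot w,\qquad B_iB_j=0\quad(i\ne j).
\end{gathered}
\end{equation}

\begin{lemma}\label{contractions}
Let $Y$ be a conic bundle with $k$ marks.
\begin{enumerate}
\item For each non-zero $e\in H^2(Y,\Q)$, the bilinear form $Q_e(y,y')=eyy'$ on $H^2(Y,\Q)$ has rank at least two.
\item If all triple products vanish on a hyperplane $\Pi\subset H^2(Y,\Q)$, then $k=0$ and $\Pi=H^2(S,\Q)$.
\item Suppose that $Y\to Y'$ is the blow-up of a complex manifold along a smooth connected curve. Then it contracts some $A_j$ or $B_j$ onto a copy of $R_j$, along the fibres of $p$. In particular, $Y'$ is a conic bundle with $k-1$ marks.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $e=x\xi+w_0+\sum s_jB_j$. By (\ref{products}), $Q_e(w,w')=x\,w\cdot w'$.

1) Suppose that $Q_e$ has rank at most one. Then $x=0$, so each $w\in H^2(S,\Q)$ is isotropic. For a form of rank at most one, isotropic vectors lie in the kernel. Thus $Q_e(w,\xi)=w_0\cdot w$ and $Q_e(w,B_j)=-s_jR_j\cdot w$ vanish for all $w$, which gives $e=0$.

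2) The subspace $\Pi\cap H^2(S,\Q)$ has codimension at most one in $H^2(S,\Q)$, so it contains $w,w'$ with $w\cdot w'\ne0$. It follows that $x=0$ for all $e\in\Pi$, and so $\Pi$ is the hyperplane $\{x=0\}$. If there were a mark $R_j$, then $B_j\in\Pi$ and $B_j^2w\ne0$ for some $w$, a contradiction.

3) Let $G$ be the exceptional divisor and $\ell$ a fibre of its ruling, so that $G\cdot\ell=-1$. Since $S$ is not uniruled and the fibres of $p$ are curves, $\Theta=p(G)$ is an irreducible curve. If $\Theta$ is not a mark then $G=p^*\Theta$, and otherwise $G$ is $A_j$ or $B_j$.

If $p$ contracts $\ell$, then $p^*\Theta\cdot\ell=0$. So $\Theta$ is a mark, and the statement follows. Suppose instead that $\ell$ maps onto $\Theta$ with degree $d\ge1$, so that $\Theta$ is rational.

If $\Theta$ is not a mark, then $d\,\Theta^2=-1$. Moreover, $\Theta$ is smooth, because $G$ is smooth and $p$ is a submersion at some point of every fibre. This contradicts the minimality of $S$.

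If $\Theta$ is a mark $R_j$, then $\Theta^2=-2$, and by symmetry we can assume $G=A_j$. From $(A_j+B_j)\cdot\ell=-2d$ we get $B_j\cdot\ell<0$. So every fibre of the ruling of $A_j$ lies in $B_j$, which is absurd.
\end{proof}

\begin{definition}\label{def:admissible}\normalfont
A threefold is \emph{admissible} if it can be presented as a conic bundle with all $37$ marks in such a way that
\begin{enumerate}
\item $K_{P/S}^3=-2$;
\item the component of $Z$ over $F$ has self-intersection $-1$ in the ruled surface $P|_F$.
\end{enumerate}
\end{definition}

Throughout, $\PP(E)$ is the bundle of lines in $E$. If $P=\PP(E)$, then $K_{P/S}^3=-2(c_1(E)^2-4c_2(E))$, so the first condition reads $c_1(E)^2-4c_2(E)=1$.

\section{The threefolds $W_n$ and their symplectic forms}

We define the threefolds in Section \ref{sec:construction}, and prove the first two parts of Theorem \ref{main} in Section \ref{sec:symplectic}.

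\subsection{The construction}\label{sec:construction}

Fix a Kummer pair $(S,R)$ with $C'=C$. Consider three curves in $C\times C$: the curve $\{w\}\times C$ for a Weierstrass point $w$, the diagonal, and the graph of the hyperelliptic involution. Let $\Gamma$, $D$ and $D'$ be the images in $S$ of their strict transforms.

The three curves in $C\times C$ are $\iota$-invariant, have self-intersections $0,-2,-2$, and each passes through six fixed points. The last two pass through the same six. Any two of the curves meet only at fixed points, and do so transversally. So $\Gamma,D,D'$ are disjoint, and we obtain the following intersection numbers.

\medskip
\begin{center}
\begin{tabular}{l|ccc}
 & $\Gamma$ & $D$ & $D'$\\ \hline
self-intersection & $-3$ & $-4$ & $-4$\\
intersection with $F$ & $1$ & $1$ & $1$\\
intersection with $K_S$ & $1$ & $2$ & $2$
\end{tabular}
\end{center}
\medskip

Each of $\Gamma,D,D'$ meets six of the curves $R_1,\dots,R_{36}$ once and misses the others. Hence $v=D-D'$ has $v^2=-8$, and it is orthogonal to $\Gamma$, $K_S$ and all components of $R$. For $n\ge0$ set
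$$\Lambda_0=\Gamma+2F,\qquad M_n=nv+8n^2F,\qquad \Lambda_n=\Lambda_0+2M_n.$$
Then $\Lambda_0^2=1$, $\Lambda_0\cdot M_n=8n^2$ and $M_n^2=-8n^2$. Using $K_S\cdot F=2$, we find
\begin{equation}\label{numbers}
\Lambda_n^2=1,\qquad \Lambda_n\cdot F=1,\qquad \Lambda_n\cdot K_S=5+32n^2,\qquad \sum_{j=1}^{36}(\Lambda_n\cdot R_j)^2=6.
\end{equation}

\begin{definition}\normalfont
Let $E_n=\OO(\Lambda_0+M_n)\oplus\OO(-M_n)$, and let $\sigma_n\subset\PP(E_n)$ be the section given by the first summand. We define $W_n$ as the blow-up of $\PP(E_n)$ along $\sigma_n\cap p^{-1}(R)$.
\end{definition}

For all $n$ we have $c_1(E_n)=\Lambda_0$ and $c_2(E_n)=0$. The curve $\sigma_n\cap p^{-1}(F)$ has self-intersection $-\Lambda_n\cdot F=-1$ in $\PP(E_n|_F)$. So each $W_n$ is admissible, and in particular projective and simply connected.

\subsection{Symplectic forms on $W_n$}\label{sec:symplectic}

\begin{lemma}\label{diffeo}
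There is a diffeomorphism $\Phi_n:W_n\to W_0$ with $p\circ\Phi_n=p$, whose differential is complex linear on $\ker dp$ at every point.
\end{lemma}
\begin{proof}
Complex rank two bundles over a four-manifold are classified by their Chern classes, so there is a smooth isomorphism $\psi_0:E_n\to E_0$. Let $U$ be a tubular neighbourhood of $R$. Since $M_n\cdot R_j=0$ for all $j$, the bundle $\OO(M_n)$ is smoothly trivial over $U$. Hence there is a smooth isomorphism $\psi_1:E_n|_U\to E_0|_U$ that respects the two summands. Rescaling it on one summand, we can assume that $g=\psi_0^{-1}\psi_1$ has determinant one.

Now $g$ is a section of a bundle with $2$-connected fibre $SL_2(\C)$, and $U$ retracts onto $R$. So $g$ is homotopic to the identity. Cutting off the homotopy, we obtain a smooth isomorphism $\psi:E_n\to E_0$ that agrees with $\psi_1$ near $R$.

Away from $R$, let $\Phi_n$ be the projectivisation of $\psi$, which is holomorphic on each fibre. Over a small neighbourhood $O$ of a point of $R$, choose holomorphic trivialisations of the summands of $E_n$ and $E_0$. They identify both threefolds with the blow-up $Y$ of $O\times\CP^1$ along $(R\cap O)\times\{[1:0]\}$. The action of $\C^*$ on $\CP^1$ fixing $[1:0]$ and $[0:1]$ lifts to a holomorphic action on $Y$. The projectivisation of $\psi$ is given by $y\mapsto u(p(y))\cdot y$ for a smooth function $u:O\to\C^*$. This formula defines a diffeomorphism of the whole of $Y$. On $\ker dp_y$ its differential agrees with that of the biholomorphism given by the constant $u(p(y))$.
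\end{proof}

The next proof uses the argument of Thurston \cite{Th}, in the form given by Gompf \cite{Go}.

\begin{proposition}\label{symplectic}
The threefolds $W_n$ satisfy parts 1) and 2) of Theorem \ref{main}.
\end{proposition}
\begin{proof}
1) Let $J$ be the complex structure of $W_0$, let $\eta$ be a K\"ahler form on $S$ with integral class, and let $\omega_n$ be a K\"ahler form on $W_n$. Consider two functions on the unit tangent bundle of $W_0$:
$$\zeta\mapsto p^*\eta(\zeta,J\zeta),\qquad \zeta\mapsto(\Phi_{n*}\omega_n)(\zeta,J\zeta).$$
The first is non-negative and vanishes exactly on $\ker dp$. By Lemma \ref{diffeo} the second is positive there. By compactness, the form
$$\Omega_n=\Phi_{n*}(\omega_n+b\,p^*\eta)=\Phi_{n*}\omega_n+b\,p^*\eta$$
tames $J$ for all large $b$. The form $\omega_n+b\,p^*\eta$ is K\"ahler on $W_n$, and the closed forms that tame $J$ make up a convex set of symplectic forms. So $W_n$ is symplectic deformation equivalent to $W_0$. In particular, $\Phi_n$ preserves $c_1$.

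2) The class $-K_{W_n}$ is positive on all components of the fibres of $p$, so it is $p$-ample. Choose an integer $a$ such that $c_1(W_n)+a\,p^*[\eta]$ is ample for all $n\le N$, and take $\omega_n$ in this class. For a large integer $b$, the forms $\Omega_0,\dots,\Omega_N$ tame $J$ and have the same integral class. Moser's theorem, applied to the segments joining them, shows that they are isotopic.
\end{proof}

\section{Proof of Theorem \ref{main}}

In Section \ref{sec:height} we use instability to define the height. In Section \ref{sec:limits} we apply Mori theory to limits of admissible threefolds. The two are combined in Section \ref{sec:end}.

\subsection{Unstable bundles and the height}\label{sec:height}

Let $X$ be an admissible threefold, presented as in Definition \ref{def:admissible}. Fix an ample class $H$ on $S$.

\begin{lemma}\label{brauer}
We have $P=\PP(E)$ for a holomorphic bundle $E$ with $c_1(E)^2-4c_2(E)=1$.
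\end{lemma}
\begin{proof}
The rank three bundle $V=p_*T_{P/S}$ carries the Killing form, and $P\subset\PP(V)$ is the bundle of isotropic lines. We have $c_1(V)=0$ and $2c_2(V)=K_{P/S}^3=-2$. By Theorem \ref{bogomolov} 1), $V$ has a saturated subsheaf of positive degree. If its rank is two, we replace it by its orthogonal complement, which has the same degree. So $V$ has an invertible subsheaf $M$ of positive degree.

The Killing form restricted to $M$ is a section of $M^{-2}$, and therefore vanishes. Thus $M$ defines a rational section of $P$. Its closure is a divisor of degree one on the fibres, and so $P$ is the projectivisation of a holomorphic bundle.
\end{proof}

Let $\alpha$ be a class in $H^2(X,\Z)$ or $H^2(P,\Z)$ of degree one on a general fibre of $p$. Set
$$\lambda(\alpha)=-p_*(\alpha^2)\in H^2(S,\Z).$$
We call an effective divisor on $X$ \emph{destabilising} if it has degree one on a general fibre and its class satisfies $\lambda(\alpha)\cdot F>0$. This notion does not depend on the presentation of $X$, since $X$ determines $p$ and $R$, and $F$ is the only irrational component of $R$.

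\begin{proposition}\label{destab}
An admissible threefold contains a destabilising divisor. The class $\alpha$ of any such divisor satisfies $\lambda(\alpha)\cdot F=1$, and $\lambda(\alpha)$ modulo $\langle R\rangle$ is independent of the divisor.
\end{proposition}
\begin{proof}
If $\alpha=\alpha'+\sum m_jB_j$ with $\alpha'\in H^2(P,\Z)$, then (\ref{products}) gives $\lambda(\alpha)=\lambda(\alpha')+\sum m_j^2R_j$. Since $\langle R\rangle$ is orthogonal to $F$, we can work with divisors on $P=\PP(E)$.

The prime divisors of degree one on the fibres correspond to saturated invertible subsheaves $L\subset E$. The divisor $\sigma_L$ corresponding to $L$ has class $c_1(\OO_{\PP(E)}(1))+c_1(E)-c_1(L)$. From this we get
$$\lambda(\sigma_L)=\Lambda_L:=2c_1(L)-c_1(E).$$
Any effective divisor of degree one has the form $\sigma_L+p^*\Theta$ with $\Theta\ge0$, and
\begin{equation}\label{shift}
\lambda(\sigma_L+p^*\Theta)=\Lambda_L-2\Theta.
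\end{equation}

\textbf{1. Existence.} Theorem \ref{bogomolov} 2) provides $L$ with $\Lambda_L^2>0$ and $\Lambda_L\cdot H>0$. As $F^2=0$ and $F\cdot H>0$, the Hodge index theorem gives $\Lambda_L\cdot F>0$. So the strict transform of $\sigma_L$ is destabilising.

\textbf{2. The upper bound.} We claim that $\Lambda_L\cdot F\le1$ for every saturated $L$. The map $L\to E$ vanishes at finitely many points, so $L|_F$ generates a line subbundle of $E|_F$ of degree at least $c_1(L)\cdot F$. The corresponding section of $P|_F$ has self-intersection at most $-\Lambda_L\cdot F$. On the other hand, $P|_F$ contains a section of self-intersection $-1$, by Definition \ref{def:admissible}. Every other section meets it non-negatively, and hence has self-intersection at least $1$. This proves the claim.

Now let $\sigma_L+p^*\Theta$ be the image of a destabilising divisor. Since $F$ is nef, (\ref{shift}) and the claim force $\Lambda_L\cdot F=1$ and $\Theta\cdot F=0$. By Lemma \ref{kummerfacts} 3), the class of $\Theta$ lies in $\langle R\rangle$. Hence $\lambda(\alpha)\equiv\Lambda_L$ modulo $\langle R\rangle$.

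\textbf{3. Uniqueness.} Suppose that $L_1\ne L_2$ are saturated, with $\Lambda_{L_i}\cdot F=1$. Then $L_1\oplus L_2\to E$ is injective. Its determinant vanishes on an effective divisor of class $-\frac12(\Lambda_{L_1}+\Lambda_{L_2})$. This class has degree $-1$ on the nef curve $F$, a contradiction.
\end{proof}

\begin{definition}\label{def:height}\normalfont
Let $\alpha$ be the class of a destabilising divisor on $X$, and put $\lambda=\lambda(\alpha)$. The \emph{height} of $X$ is
$$h(X)=-(2\lambda-K_S)^2-2\sum_{j=1}^{36}(\lambda\cdot R_j)^2.$$
\end{definition}

\begin{corollary}\label{heights}
The height depends only on the complex manifold $X$, and $h(W_n)=128n^2$.
\end{corollary}
\begin{proof}
Let $u$ be the orthogonal projection of $2\lambda-K_S$ to the orthogonal complement of $R_1,\dots,R_{36}$. Since $R_j^2=-2$ and $K_S\cdot R_j=0$ for $j\ge1$, we have $h(X)=-u^2$. Changing $\lambda$ by an element of $\langle R\rangle$ changes $u$ by a multiple of $F$. This does not affect $u^2$, because $F^2=0$ and $u\cdot F=2-2=0$. So the first statement follows from Proposition \ref{destab}.

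On $W_n$ the strict transform of $\sigma_n$ is destabilising, with $\lambda\equiv\Lambda_n$ modulo $\langle R\rangle$. By (\ref{numbers}),
$$h(W_n)=-\bigl(4-4(5+32n^2)+4\bigr)-12=128n^2.\qedhere$$
\end{proof}

\subsection{Projective limits of conic bundles}\label{sec:limits}

\begin{proposition}\label{tower}
Let $\cY\to\D$ be a family with $Y_0$ projective. Suppose that $Y_{t_i}$ is a conic bundle with $k$ marks for a sequence $t_i\to0$. Then, after shrinking $\D$, there are morphisms of families
$$\cY=\cY^k\to\cY^{k-1}\to\dots\to\cY^0\to\cS,$$
where the last is a $\CP^1$-bundle and the others are blow-ups along families of smooth connected curves. For large $i$ the composition $Y_{t_i}\to S_{t_i}$ is the projection $p$, and the $k$ centres map isomorphically onto the $k$ marks.
\end{proposition}
\begin{proof}
We argue by induction on $k$. Since $\chi(\OO_{Y_0})=5$, Theorem \ref{mori} gives a contraction $\varphi$ of $Y_0$. The cohomology ring of $Y_0$ is that of $Y_{t_i}$, so parts 1) and 2) of Lemma \ref{contractions} apply to it. We go through the three types of contraction.

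\emph{Case 1.} Suppose that $\varphi$ contracts a plane or a quadric $G$ to a point. The group $H_2(G,\Q)$ is spanned by curves, and their classes in $Y_0$ are proportional. So a hyperplane in $H^2(Y_0,\Q)$ restricts to zero on $G$. Then $Q_e$ has rank at most one for the non-zero class $e=[G]$. This is excluded by Lemma \ref{contractions} 1).

\emph{Case 2.} Suppose that $\varphi:Y_0\to S_0$ is a conic bundle. We have $R^1\varphi_*\Q=0$, and all components of fibres have proportional classes. By the Leray spectral sequence, $\varphi^*H^2(S_0,\Q)$ is a hyperplane. All triple products vanish on it. So Lemma \ref{contractions} 2) shows that $k=0$, and that this hyperplane consists of the classes pulled back by $p$.

The general fibres of $\varphi$ and $p$ both annihilate this hyperplane, and $c_1$ has degree $2$ on both. Hence they have the same class. A singular fibre of $\varphi$ would contain a line representing half of this class, and the integral class $\xi$ would have degree $\frac12$ on it. So $\varphi$ is a $\CP^1$-bundle, and Theorem \ref{stability} 2) extends it to $\cY\to\cS$. For large $i$ this restricts to $p$ on $Y_{t_i}$, since the fibres of the two bundles have the same class.

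\emph{Case 3.} Suppose that $\varphi$ is the blow-up of a smooth curve. By Theorem \ref{stability} 1) it extends to a blow-up $\cY\to\cY'$, where $Y'_0$ is projective. For large $i$, Lemma \ref{contractions} 3) shows that $Y'_{t_i}$ is a conic bundle with $k-1$ marks, and that the centre maps isomorphically onto the remaining mark. We apply the induction hypothesis to $\cY'$.
\end{proof}

\subsection{Proof of Theorems \ref{invariance} and \ref{main}}\label{sec:end}

We say that a family $\cX\to\D$ is \emph{presented} if it is the blow-up of a $\CP^1$-bundle $\cP\to\cS$ along a submanifold $\cZ$, where $\cS\to\D$ is a family of surfaces and $\cZ$ maps isomorphically onto a hypersurface $\cR\subset\cS$ that is smooth over $\D$.

\begin{lemma}\label{presented}
Suppose that $\cX\to\D$ is presented, and that the presentation of one fibre satisfies Definition \ref{def:admissible}. Then all fibres are admissible and have the same height.
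\end{lemma}
\begin{proof}
By Lemma \ref{kummerdef}, each $(S_t,R_t)$ is a Kummer pair. The two intersection numbers in Definition \ref{def:admissible} are constant in $t$. So all fibres are admissible, and in particular projective and simply connected.

By Proposition \ref{destab}, each fibre contains a destabilising divisor. As $H^2(\cX,\Z)$ is countable, one class $\alpha$ is represented by such a divisor on uncountably many fibres. By Lemma \ref{spread} 1), $\alpha$ is effective on every fibre. The map $p_*$ and the classes of $K_S$ and of the $R_j$ do not depend on $t$. So $\alpha$ is the class of a destabilising divisor on every fibre, and Definition \ref{def:height} gives the same number for all $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{invariance}]
Let $\mathcal T\subset\D$ be the set of $t$ for which $X_t$ is admissible. Near a point of $\mathcal T$, Theorem \ref{stability} extends the blow-up and the $\CP^1$-bundle. The centre still embeds in the base for nearby $t$, so the family is presented near this point. By Lemma \ref{presented}, $\mathcal T$ is open and the height is locally constant on it. Since $\mathcal T$ is non-empty, Lemma \ref{spread} 2) shows that all fibres are projective.

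It remains to prove that $\mathcal T$ is closed. After a change of coordinate, suppose that $t_i\to0$ with $t_i\in\mathcal T$. Apply Proposition \ref{tower} with $k=37$, and fix one $t^*=t_i$ with $i$ large. Denote the centres of the blow-ups by $\cZ_0,\dots,\cZ_{36}$, numbered so that $Z_{j,t^*}$ maps isomorphically onto $R_j\subset S_{t^*}$.

For any $t$, the push-forward of $Z_{j,t}$ to $S_t$ has the class of $R_j$, which is primitive by Lemma \ref{kummerfacts} 2). So $Z_{j,t}$ maps birationally onto an irreducible curve $R_{j,t}$ in this class. By adjunction, the arithmetic genus of $R_{j,t}$ equals the genus of $R_j$, which is also the genus of $Z_{j,t}$. Hence $R_{j,t}$ is smooth, and $Z_{j,t}$ maps isomorphically onto it. The curves $R_{j,t}$ have distinct classes and zero mutual intersection numbers, so they are disjoint. Thus the family is presented near $0$.

Over each $R_j$, this presentation of $X_{t^*}$ contracts one of the two ruled surfaces. Whenever it is not the one contracted in an admissible presentation of $X_{t^*}$, we perform the elementary transformation of $\cP$ along $\cZ_j$. After this, Lemma \ref{presented} applies and gives $0\in\mathcal T$. So $\mathcal T=\D$, and the height is constant.
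\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Parts 1) and 2) are Proposition \ref{symplectic}. By Theorem \ref{invariance}, every threefold that is K\"ahler deformation equivalent to $W_n$ is admissible of height $h(W_n)$. By Corollary \ref{heights} these heights are distinct, which proves 3).
\end{proof}

\section{Proof of Theorem \ref{higher}}

Set $m=\dim A$. We say that a compact K\"ahler manifold of dimension $m+3$ has \emph{Albanese height $c$} if its Albanese map is a surjection onto a torus of dimension $m$, and its fibre over some regular value is an admissible threefold of height $c$.

\begin{lemma}\label{albanese}
If one fibre of a family $\cX\to\D$ of K\"ahler manifolds has Albanese height $c$, then all fibres do.
\end{lemma}
\begin{proof}
The Albanese map of $X_t$ is a surjection onto an $m$-dimensional torus exactly when $b_1(X_t)=2m$ and the product of a basis of $H^1(X_t,\Q)$ is non-zero. This condition is topological, so it holds for all $t$.

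Since $\D$ is connected, it suffices to treat small discs, over which $\cX$ has a holomorphic section. The Albanese maps then form a proper holomorphic map $a:\cX\to\mathcal A$ to a family of tori. Its critical values form a closed analytic subset of $\mathcal A$. This subset meets each torus in the critical values of its Albanese map, so by Sard's theorem it contains none of the tori. Its complement $\mathcal A^\circ$ is therefore connected and meets every torus. Over $\mathcal A^\circ$ the map $a$ is a proper submersion with K\"ahler fibres. Any two points of $\mathcal A^\circ$ are joined by a chain of holomorphic discs, and we apply Theorem \ref{invariance} along the chain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
The varieties $W_n\times A$ are symplectic deformation equivalent by Theorem \ref{main} 1). Since $W_n$ is simply connected, the Albanese map of $W_n\times A$ is the projection to $A$. So this variety has Albanese height $c$ only for $c=128n^2$, and the theorem follows from Lemma \ref{albanese}.
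\end{proof}

\end{document}
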